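# Separation of time-scales for the Fredrickson–Andersen model and its Brownian net limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the one-dimensional Fredrickson–Andersen model FA-1f and the biased annihilating branching process when the equilibrium density $q$ tends to zero. Particles then die on a much shorter time-scale than they are born. We prove that, after rescaling space by $q/2$ and time by $4q^{-3}$, both models converge to the branching-coalescing point set of the Brownian net, from arbitrary initial conditions. For the second model this answers a question of Schertzer, Sun and Swart. The limit is identified through a duality that holds only after the fast states have been projected out, with an error controlled by entropy production. We also show that the spectral gap is $(1+o(1))q^3/4$, and that for all small $q$ the process converges to equilibrium from every non-empty configuration.

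## 1 Overview and main results

Kinetically constrained models describe liquids near the glass transition, where a region can rearrange only if a mobile region lies next to it. The simplest example is the one-spin facilitated model of Fredrickson and Andersen [FA84]. We call its mobile sites *particles*, identify a configuration with the set $\eta\subset\mathbb Z$ of its particles, and write $\eta_x=1_{\{x\in\eta\}}$.

**Definition 1.1 (One-spin facilitated model).** Fix $\kappa>0$ and $q\in(0,1)$, and put $p=1-q$. Let $c_x(\eta)$ equal $0$, $1$ or $\kappa$ according as $x$ has zero, one or two occupied neighbours. In the process $(\eta(t))_{t\ge0}$, an empty site $x$ becomes occupied at rate $qc_x$, and an occupied site $x$ becomes empty at rate $pc_x$. We denote the generator by $\mathcal L$.

The Bernoulli product measure $\pi$ of density $q$ is reversible. The case $\kappa=1$ is FA-1f. The case $\kappa=2$ is, up to a constant time change, the *biased annihilating branching process* (BABP) of Neuhauser and Sudbury [NS93] with branching parameter $q/p$. Neither process is attractive.

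The regime of physical interest is low temperature, $q\to0$. An isolated particle gives birth at rate $2q$, and after a time of order one either parent or child dies. Particles should therefore perform random walks at rate $q$, coalesce on meeting, and branch at a rate of order $q^2$. This picture is standard in physics [RS03]. It suggests the rescaling
$$
\Xi^q_t:=\tfrac q2\,\eta(tT),\qquad T:=4q^{-3}.
$$
On this scale both the death rate and the effective branching rate diverge, so the generators do not converge. The candidate limit was constructed by Sun and Swart [SS08]. Let $\mathcal K$ be the compact metrizable space of closed subsets of $\mathbb R$ with the Fell topology.

**Definition 1.2 (Branching-coalescing point set).** For $A\in\mathcal K$, let $\xi^A_t$ be the set of positions at time $t$ of the paths of the standard Brownian net that start in $A\times\{0\}$.

This is a Feller process on $\mathcal K$ with continuous paths, and $\xi^A_t$ has locally bounded intensity for $t>0$ [SS08, Theorem 1.11 and Proposition 1.12]. If $0\in A$, it contains the right-most path from the origin, a Brownian motion with drift $1$.

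Convergence to the net is known for branching-coalescing random walks [SS08, NRS15, SSY24] and for the ancestral lineages of a spatial $\Lambda$-Fleming–Viot process [EFS17]. All these systems are built from a collection of paths. Schertzer, Sun and Swart [SSS17, Section 8.1] name the BABP as a model that should belong to the same class, and leave its convergence as an open problem. We prove convergence of the particle configuration for every $\kappa$.

**Theorem 1.3.** *Fix $\kappa>0$. If $\Xi^q_0$ converges in law to a random closed set $A$ as $q\to0$, then*
$$
(\Xi^q_t)_{t\ge0}\Longrightarrow(\xi^A_t)_{t\ge0}\quad\text{in the Skorohod space } D([0,\infty),\mathcal K).
$$

This covers equilibrium, where $A$ is Poisson with intensity $2$, a single particle, where $A=\{0\}$, and a quench from any fixed positive density, where $A=\mathbb R$. We identify the limit through the following dual.

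**Definition 1.4 (Expanding intervals).** Let $J_0$ be a finite union of bounded open intervals with distinct endpoints, called *walls*. The walls move as independent Brownian motions, with drift $-1$ for left endpoints and $+1$ for right endpoints. Two walls that meet both disappear. We write $J_t$ for the resulting union of intervals.

Our second result concerns the spectral gap $\gamma(q)$ of $\mathcal L$ in $L^2(\pi)$. For FA-1f, Cancrini, Martinelli, Roberto and Toninelli [CMRT08] proved that $\gamma(q)$ lies between two constant multiples of $q^3$. We determine the constant.

**Theorem 1.5.** *For every $\kappa>0$, $\ \lim_{q\to0}q^{-3}\gamma(q)=1/4$.*

Finally, FA-1f is conjectured to converge to $\pi$ from every non-empty configuration. The results known to us require large $q$, in particular $q>1/2$ [BCMRT13, MV19, BDT19]. See [MST25] for the conjecture and for the BABP, where more is known. The scaling limit gives the conjecture at low temperature.

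**Theorem 1.6.** *For every $\kappa>0$ there is $q_0>0$ such that, for $q<q_0$ and every $\eta(0)\neq\emptyset$, the law of $\eta(t)$ converges weakly to $\pi$ as $t\to\infty$.*

We make no claim about intermediate values of $q$.

**Remark 1.7.** The guiding idea comes from Blath, Buzzoni, González Casanova and Wilke Berenguer [BBGW19], who met diverging rates in the seed bank diffusion. They replace the fast transitions by a projection, take the limit on the dual side, and transfer it back by duality. Their duality is exact before the limit. Ours is approximate, and the main new step is the error bound in Lemma 3.2.

Several other tools are borrowed. The empty-interval duality for branching-coalescing walks goes back to [BBD90]; see also [GTZ20]. The reference model of Section 2 was compared with FA-1f, up to constants, in [HMT22]. The localized entropy estimate follows the method of [HS77, Fr90], and squaring the generator in Section 4.1 is Knabe's device [Kn88].

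Throughout, $c,C>0$ are constants that may depend on $\kappa$, on the macroscopic time and on the test functions. They do not depend on $q$ or on the initial configuration, and $q$ is taken sufficiently small.

## 2 Scaling limits for the dual process

### 2.1 A reference model with an exact dual

For an edge $e$ of $\mathbb Z$, let $E_e$ be conditional expectation under $\pi$ given the configuration outside $e$ and the indicator that $e$ contains a particle. Put
$$
h_e:=\mathrm{Id}-E_e,\qquad \mathcal L_0:=-\sum_e h_e .
$$
Thus $\mathcal L_0$ resamples each non-empty edge at rate one, conditioned to stay non-empty.

For finite $I\subset\mathbb Z$ let $\chi_I(\eta):=1_{\{\eta\cap I=\emptyset\}}$. A *wall* of $I$ is an edge $\{y,y'\}$ with $y\in I$ and $y'\notin I$. If $e$ is not a wall, then $E_e\chi_I=\chi_I$. If $e=\{y,y'\}$ is a wall, checking the cases of empty and non-empty $e$ gives
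$$
E_e\chi_I=r\,\chi_{I\setminus\{y\}}+(1-r)\,\chi_{I\cup\{y'\}},\qquad r:=\frac p{1+p}. \tag{2.1}
$$
So $\mathcal L_0$ is dual to the chain $(I_s)_{s\ge0}$ in which every wall moves outwards at rate $1-r$ and inwards at rate $r$. We call its generator $\mathcal A$. Its walls are independent random walks that annihilate on meeting. Each has jump rate one and outward drift $q/(1+p)$.

### 2.2 Passing to the limit

The continuum duality is essentially known [SS08, GTZ20]. We include the short argument.

**Lemma 2.1.** *For $A\in\mathcal K$ and $t>0$, $\ \mathbb P(\xi^A_t\cap J_0=\emptyset)=\mathbb P(A\cap J_t=\emptyset)$.*

*Proof.* At time $t$, start a dual right-most path of the net at each left endpoint of $J_0$ and a dual left-most path at each right endpoint. In backward time, these are the walls of $(J_s)$ until the first meeting time $\tau$. We use the wedge characterization of the net [SS08, Theorem 1.10 and the proof of Proposition 1.12]. It gives, for fixed $s\le t$ and almost surely on $\{\tau>s\}$, that $\xi^A_t\cap J_0=\emptyset$ if and only if $\xi^A_{t-s}\cap J_s=\emptyset$.

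Put $U(s,J)=\mathbb P(\xi_s^A\cap J=\emptyset)$. The net is independent on disjoint time intervals. Hence, before $\tau$, the process $U(t-s,J_s)$ agrees with the martingale obtained by conditioning $\{\xi_t^A\cap J_0=\emptyset\}$ on the net in $[t-s,t]$. By path continuity and bounded intensity, $U$ is continuous in $s>0$ and in the walls, including at collisions. Stop when two walls come within distance $\delta$, and let $\delta\to0$. This gives
$$
U(t,J_0)=\mathbb E[U(t-\tau,J_\tau);\tau<t]+\mathbb P(A\cap J_t=\emptyset,\ \tau\ge t).
$$
Since $J_\tau$ has one interval fewer, the claim follows by induction. ∎

From now on we randomize the starting point. Let $J_0=\bigcup_{i\le k}(Y_{2i-1},Y_{2i})$, where the $Y_i$ are independent and have smooth densities with disjoint compact supports in increasing order. Put
$$
I_0:=\{x\in\mathbb Z:qx/2\in J_0\},\qquad \Psi(F):=\mathbb P(F\cap J_0=\emptyset)\quad(F\in\mathcal K).
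$$
The map $F\mapsto1_{\{F\cap J=\emptyset\}}$ is continuous at $F$ unless a wall of $J$ is one of the countably many endpoints of the components of $\mathbb R\setminus F$. So $\Psi$ is continuous. The functions $\Psi$ determine avoidance probabilities, and therefore laws on $\mathcal K$.

Identify walls with their midpoints, and let $\|I\|$ be the largest modulus of a wall of $I$.

**Lemma 2.2.** *Fix $t>0$.*

*(a) Let $\eta^q$ be independent of $(I_s)$, with $\frac q2\eta^q\to A\in\mathcal K$ in probability. If $q^2s_q/4\to t$, then $\mathbb E\,\chi_{I_{s_q}}(\eta^q)\to\mathbb E\,\Psi(\xi^A_t)$.*

*(b) For all $s\le4t/q^2$, $K\ge1$ and edges $e$,*
$$
\mathbb P\big(e\text{ is a wall of }I_s,\ \|I_s\|\ge(K-1)/q\big)\le Cq\,e^{-2K}.
$$
*Part (b) also holds if the densities of the $Y_i$ are only bounded.*

*Proof.* (a) By Donsker's theorem the rescaled walks converge to the Brownian motions of Definition 1.4. Their meeting times converge too, because Brownian paths cross immediately after meeting. The walls of $J_t$ have densities, so the expectation converges to $\mathbb P(A\cap J_t=\emptyset)$. Apply Lemma 2.1.

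(b) The walls are among $2k$ independent walks $W_i$. Each starts within distance $C/q$ of the origin, with point probabilities at most $Cq$. Its displacement $S$ satisfies $\mathbb E e^{2q|S|}\le C$. Therefore
$$
\mathbb P(W_i=y)\le Cq\,\mathbb P(|S|\ge|y|-C/q)\le Cq\,e^{-2q|y|}.
$$
Either $e$ itself has modulus at least $(K-1)/q$, or a second, independent walk does. In both cases the claim follows. ∎

## 3 Scaling limits for the particle system

### 3.1 Separation of time-scales through an approximate duality: a strategy

The proof of Theorem 1.3 has three steps.

- **i)** We project out the short-lived pairs. On the projected duality function, $\mathcal L$ acts like $q\mathcal L_0$, up to an error that measures the failure of detailed balance.
- **ii)** We bound this error by entropy production, after a short initial period.
- **iii)** We show that nothing moves macroscopically during the initial period.

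Let $\mu$ be a law on configurations and $\Lambda_n=\{-n,\dots,n\}$. For $\eta\subset\Lambda_n$, write $\mu(\eta)$ for the marginal probability. For $|x|<n$, call $(\eta,x)$ a *birth* if $x\notin\eta$ and $x$ has an occupied neighbour. Define the current and the dissipation by
$$
j(\eta,x):=q\mu(\eta)-p\mu(\eta\cup\{x\}),\qquad
d_x:=\sum_{\eta:\,(\eta,x)\text{ birth}}\Big(\sqrt{q\mu(\eta)}-\sqrt{p\mu(\eta\cup\{x\})}\Big)^2 .
$$
We have $d_x\le1$, and $d_x$ increases with the window $\Lambda_n$ by Minkowski's inequality. Put
$$
\rho_x:=\mu(\eta_x=1),\qquad N_n:=\sum_{|x|\le n}\rho_x,\qquad D_n:=\sum_{|x|<n}d_x ,
$$
where $D_n$ is computed in $\Lambda_n$.

For a set $G$ of births at $x$, let $d_x(G)$ be the corresponding part of $d_x$, and let $G^x=\{\eta\cup\{x\}:\eta\in G\}$. Minkowski's inequality gives
$$
\big|\sqrt{q\mu(G)}-\sqrt{p\mu(G^x)}\big|\le\sqrt{d_x(G)}. \tag{3.1}
$$
From $|a-b|\le2\sqrt a\,|\sqrt a-\sqrt b|+(\sqrt a-\sqrt b)^2$ and the Cauchy–Schwarz inequality,
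$$
\sum_{\eta\in G}|j(\eta,x)|\le2\sqrt{q\mu(G)\,d_x}+d_x. \tag{3.2}
$$

Small dissipation forces particles to be far apart.

**Lemma 3.1.** *For $-n<x<x+m<n$, let $g_m(x)$ be the probability that $x$ and $x+m$ are consecutive particles. Then*
$$
g_m(x)\le Cq\rho_x+\frac{Cm}q\sum_{y=x+1}^{x+m}d_y. \tag{3.3}
$$
*Moreover, for $1\le\ell\le q^{-3/4}$,*
$$
N_{n-1}\le C\Big(1+\frac n\ell+\frac{\ell^2}q D_n\Big). \tag{3.4}
$$

*Proof.* Let $d_{y,x}$ be the part of $d_y$ coming from births in which $x$ is the first or the second particle to the left of $y$. Then $\sum_xd_{y,x}\le2d_y$.

By (3.1), $\sqrt{pg_1(x)}\le\sqrt{q\rho_x}+\sqrt{d_{x+1,x}}$. For $m\ge2$, move the right particle one step to the left, by a birth at $x+m-1$ followed by a death at $x+m$. Two applications of (3.1) give
$$
\sqrt{qg_m(x)}\le\sqrt{qg_{m-1}(x)}+\sqrt{d_{x+m-1,x}}+\sqrt{d_{x+m,x}}.
$$
Iterating and applying Cauchy–Schwarz proves (3.3), even with $d_{y,x}$ in place of $d_y$. Summing this stronger form over $x$ yields
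$$
\sum_xg_m(x)\le CqN_{n-1}+CmD_n/q .
$$
At most $2n/\ell$ gaps between consecutive particles in $\Lambda_{n-1}$ are longer than $\ell$. Hence
$$
N_{n-1}\le1+2n/\ell+C\ell qN_{n-1}+C\ell^2D_n/q,
$$
and the third term can be absorbed on the left. ∎

**Step i)** Construct $\eta^*$ from $\eta$ as follows. In each maximal run of exactly two adjacent particles, delete one of the two by an independent fair coin. Put
$$
\chi_I^*(\eta):=\mathbb E[\chi_I(\eta^*)\mid\eta].
$$
If no wall of $I$ has both endpoints occupied, then $\chi_I^*(\eta)=\chi_I(\eta)$.

Let $d[I]$ and $\rho[I]$ be the sums of $d_x$ and $\rho_x$ over all sites within distance $4$ of an endpoint of a wall of $I$.

**Lemma 3.2 (Approximate duality).** *Let $I\subset\Lambda_{n-6}$ have at most $2k$ walls. For every law $\mu$,*
$$
\big|\mu(\mathcal L\chi_I^*)-q\,\mu(\mathcal L_0\chi_I)\big|\le C\Big(d[I]+q\sqrt{d[I]\rho[I]}\Big).
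$$

*Proof.* We express both terms through the same currents. Pairing each birth with the reverse death gives
$$
\mu(\mathcal L\chi_I^*)=\sum_{\text{births}}j(\eta,x)\,c_x(\eta)\big[\chi_I^*(\eta\cup\{x\})-\chi_I^*(\eta)\big].
$$
For the second term, fix an edge $e$ and the configuration outside it, and put $\varphi=E_e\chi_I-\chi_I$. Then $\varphi(00)=0$ and $p\varphi(10)+p\varphi(01)+q\varphi(11)=0$. Therefore
$$
q\sum_\sigma\mu(\sigma)\varphi(\sigma)=\big(q\mu(10)-p\mu(11)\big)\varphi(10)+\big(q\mu(01)-p\mu(11)\big)\varphi(01).
$$
So the difference to be estimated equals $\sum_{\text{births}}j(\eta,x)w(\eta,x)$, where
$$
w(\eta,x)=c_x(\eta)\big[\chi_I^*(\eta\cup\{x\})-\chi_I^*(\eta)\big]-\sum_{y\in\eta,\ |y-x|=1}\big(E_{\{x,y\}}\chi_I-\chi_I\big)(\eta).
$$

Clearly $|w|\le C$. Also $w=0$ unless $V_x:=\{x-2,\dots,x+2\}$ contains a wall. Indeed, suppose that it does not. Then the sum over $y$ vanishes. If $V_x\subset I$, both values of $\chi_I^*$ are zero. If $V_x\cap I=\emptyset$, they agree, because adding $x$ affects $\eta^*$ only in $V_x$.

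Call a birth *clean* if $\eta$ has exactly one particle $y$ in $V_x$ and no wall has both endpoints occupied. For a clean birth, put $\eta'=(\eta\setminus\{y\})\cup\{x\}$. Then $c_x=1$, and $\{x,y\}$ is a maximal run of $\eta\cup\{x\}$. Hence
$$
\chi_I^*(\eta\cup\{x\})=\tfrac12\big(\chi_I^*(\eta)+\chi_I^*(\eta')\big)=\tfrac12\big(\chi_I(\eta)+\chi_I(\eta')\big).
$$
On the other hand,
$$
E_{\{x,y\}}\chi_I(\eta)=\frac{p\chi_I(\eta)+p\chi_I(\eta')+q\chi_I(\eta\cup\{x\})}{1+p}.
$$
Thus $|w|\le Cq$ for clean births. By (3.2), they contribute at most $Cq\big(\sqrt{q\rho[I]d[I]}+d[I]\big)$.

Every other birth with $w\ne0$ requires two particles at distance at most $4$ near a wall. By (3.3), this has probability $b\le C(q\rho[I]+d[I]/q)$. By (3.2), these births contribute at most $C\big(\sqrt{qb\,d[I]}+d[I]\big)$. Both contributions satisfy the stated bound. ∎

**Step ii)** Now let $\mu=\mu_s$ be the law of $\eta(s)$, with $\eta(0)\ne\emptyset$. For $s>0$ all finite marginals are strictly positive. Let $H_n$ be the relative entropy of $\mu_s$ with respect to $\pi$ on $\Lambda_n$. For $X\in\{H,D,N\}$ put
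$$
\bar X:=q\sum_{n\ge1}e^{-qn}X_n .
$$

**Lemma 3.3.** *Fix $t>0$ and put $u=5\log(1/q)$. There is a deterministic time $s_0\in(0,q^{-19/10}]$ such that*
$$
\int_{s_0}^{tT}\bar D\,ds\le Cu^2q^{-7/10},\qquad\int_{s_0}^{tT}\bar N\,ds\le Cq^{-13/4}.
$$

*Proof.* Differentiating the entropy gives
$$
H_n'=\sum_{|x|\le n}\ \sum_{\text{births }(\eta,x)\text{ in }\Lambda_{n+1}}c_x(\eta)\,j(\eta,x)\log\frac ba .
$$
Here $a=q\mu(\eta\cap\Lambda_n)$ and $b=p\mu((\eta\cap\Lambda_n)\cup\{x\})$ use the marginal on $\Lambda_n$.

For $|x|<n$, sum over the two outer sites and use $(a-b)\log(b/a)\le-4(\sqrt a-\sqrt b)^2$. These terms total at most $-cD_n$.

For $|x|=n$, let $v\ge1$ be a cutoff. Terms with $|\log(b/a)|\le v$ are bounded by (3.2). If $\log(b/a)>v$, the sum over the outer sites is at most $Ca\log(b/a)\le Cb\,ve^{-v}$. The case $\log(b/a)<-v$ is symmetric. Writing $\delta_n=d_n+d_{-n}$, computed in $\Lambda_{n+1}$, and $N_{-1}=0$, we obtain
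$$
H_n'\le-cD_n+Cv\Big(\sqrt{q(N_{n+1}-N_{n-2})\,\delta_n}+\delta_n+e^{-v}\Big). \tag{3.5}
$$
Monotonicity in the window gives $\delta_n\le D_{n+1}-D_n$. Hence
$$
q\sum_{n\ge1}e^{-qn}\delta_n\le Cq\bar D,\qquad q\sum_{n\ge1}e^{-qn}(N_{n+1}-N_{n-2})\le Cq\bar N .
$$
Take $v=u$, sum (3.5) with these weights and apply Cauchy–Schwarz. In integrated form, this gives
$$
\bar H'\le-c\bar D+Cu\Big(\sqrt{q^3\bar N\bar D}+q\bar D+q^5\Big)\le-\tfrac c2\bar D+Cu^2q^3\bar N+q^4 .
$$
By (3.4),
$$
\bar N\le C\Big(\frac1{q\ell}+\frac{\ell^2}q\bar D\Big)\qquad(1\le\ell\le q^{-3/4}). \tag{3.6}
$$
Choosing $\ell=q^{-3/4}$ and decreasing $c$, we find
$$
\bar H'\le-c\bar D+Cu^2q^{11/4}. \tag{3.7}
$$

Since $H_n\le N_n\log(1/q)+(2n+1)\log(1/p)$, we have $\bar H\le u\bar N+C$. In particular $\bar H(0)\le Cu/q$. By (3.7), some $s_0\in(0,q^{-19/10}]$ satisfies $\bar D(s_0)\le Cuq^{9/10}$. Then (3.6) with $\ell=q^{-3/10}$ gives $\bar N(s_0)\le Cuq^{-7/10}$, so that $\bar H(s_0)\le Cu^2q^{-7/10}$.

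Integrating (3.7) from $s_0$ proves the first claim. Integrating (3.6) with $\ell=q^{-3/4}$ then gives
$$
\int_{s_0}^{tT}\bar N\,ds\le C\big(q^{-13/4}+u^2q^{-16/5}\big)\le Cq^{-13/4}. \qquad ∎
$$

**Step iii)** The initial period is macroscopically invisible.

**Lemma 3.4.** *If $\frac q2\eta(0)\to A\in\mathcal K$ and $s_0\le q^{-19/10}$, then $\frac q2\eta(s_0)\to A$ in probability.*

*Proof.* Consider an initially empty interval. The part that has remained empty can shrink only by births at its two ends, which occur at rate at most $Cq$. By time $s_0$ it loses $O(q^{-9/10})=o(1/q)$ sites in expectation. So a compact set that misses $A$ is missed by $\frac q2\eta(s_0)$ with probability tending to one.

Next, tag a particle, and move the tag to an occupied neighbour whenever its carrier dies. An isolated tag cannot move, and it acquires a neighbour at rate at most $Cq$. If the tag has neighbours, each dies at rate at least $c$, while the total flip rate at the tag and the two adjacent sites is at most $C$. With probability at least $c$, the next one or two flips at these sites therefore isolate the tag. So the tag makes at most $C(1+qs_0)=o(1/q)$ moves in expectation. Hence an open set that meets $A$ is met by $\frac q2\eta(s_0)$ with probability tending to one. ∎

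### 3.2 The Brownian net limit

*Proof of Theorem 1.3.* First let the initial conditions be deterministic, with $\Xi_0^q\to A$, and fix $t>0$. We may assume $\eta(0)\ne\emptyset$. Let $\nu_s$ be the law of $I_{qs}$, started as in Section 2.2, and define
$$
\Phi(s):=\sum_I\nu_{tT-s}(I)\,\mu_s(\chi_I^*).
$$
By (2.1),
$$
\Phi'(s)=\sum_I\nu_{tT-s}(I)\big[\mu_s(\mathcal L\chi_I^*)-q\mu_s(\mathcal L_0\chi_I)\big]-q\sum_I(\nu_{tT-s}\mathcal A)(I)\,\mu_s(\chi_I^*-\chi_I). \tag{3.8}
$$

If $(K-1)/q\le\|I\|<K/q$ with $K\in\mathbb N$, compute $d[I]$ in the window of radius $n=\lceil K/q\rceil+6$. Monotonicity gives $D_n\le e^{qn}\bar D$ and $N_n\le e^{qn}\bar N$. Lemma 2.2(b) therefore yields
$$
\sum_I\nu_{tT-s}(I)\,d[I]\le\sum_{K\ge1}Cqe^{-2K}e^{K}\bar D\le Cq\bar D,\qquad
\sum_I\nu_{tT-s}(I)\,\rho[I]\le Cq\bar N .
$$
For $M\ge1$, the bound in Lemma 3.2 is at most $C(Md[I]+q^2\rho[I]/M)$. So the first sum in (3.8) is at most $C(Mq\bar D+q^3\bar N/M)$ in modulus.

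For the second sum, the densities of the $Y_i$ are smooth and the wall drifts are $O(q)$. Hence $|\nu_0\mathcal A|\le Cq^2\nu_0^+$, where $\nu_0^+$ is obtained by taking the $Y_i$ uniform on slightly larger, still disjoint, intervals. Since $\mathcal A$ commutes with its semigroup, $|\nu_s\mathcal A|\le Cq^2\nu_s^+$ for all $s$. Also $|\mu_s(\chi_I^*-\chi_I)|\le\rho[I]$. By Lemma 2.2(b) again, the second term of (3.8) is at most $Cq^4\bar N$ in modulus.

Lemma 3.3 and the choice $M=q^{-11/40}$ now give
$$
|\Phi(tT)-\Phi(s_0)|\le C\big(Mu^2q^{3/10}+M^{-1}q^{-1/4}+q^{3/4}\big)\le Cu^2q^{1/40}\longrightarrow0 .
$$

The sets $\eta$ and $\eta^*$ are at Hausdorff distance at most one, so after rescaling they have the same limits in $\mathcal K$. By Lemmas 3.4 and 2.2(a), $\Phi(s_0)\to\mathbb E\Psi(\xi_t^A)$. Moreover $\Phi(tT)=\mathbb E\Psi(\frac q2\eta(tT)^*)$. As $\mathcal K$ is compact and the functions $\Psi$ determine laws, $\Xi_t^q\Rightarrow\xi_t^A$.

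This holds along every sequence $q\to0$ with convergent initial conditions. Compactness and the Feller property of $\xi$ therefore give, for all $f\in C(\mathcal K)$ and $t\ge0$,
$$
\sup_\eta\big|\mathbb E_\eta f(\Xi^q_t)-\mathbb E f(\xi_t^{q\eta/2})\big|\longrightarrow0 .
$$
Uniform convergence to a Feller semigroup, together with convergence of the initial laws, implies convergence in Skorohod space [EK86, Chapter 4, Theorem 2.11]. ∎

## 4 Relaxation at low temperature

### 4.1 The spectral gap

All norms in this subsection are taken in $L^2(\pi)$. Let $\mathcal E$ and $\mathcal E_0(f)=\sum_e\|h_ef\|^2$ be the Dirichlet forms of $\mathcal L$ and $\mathcal L_0$. Local functions are a core for both generators. Let $\beta_e$ be the indicator that at least one of the two sites adjacent to the edge $e$ is occupied, and put
$$
\mathcal B(f):=\sum_e\|\beta_eh_ef\|^2\le\mathcal E_0(f).
$$

**Lemma 4.1.** *The spectral gap of $\mathcal L_0$ is at least $\gamma_0:=2(1-\sqrt p)^2/(1+p)$.*

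*Proof.* Put $V(I)=p^{|I|/2}1_{\{I\neq\emptyset\}}$. A non-empty set has at least two walls, and
$$
(1-r)\sqrt p+r/\sqrt p-1=-\gamma_0/2 .
$$
Thus $\mathcal AV\le-\gamma_0V$. By duality and stationarity, with $I_0=I$,
$$
\operatorname{Cov}_\pi(\chi_I,e^{s\mathcal L_0}\chi_I)=\mathbb E\big[p^{|I\cup I_s|}-p^{|I|+|I_s|}\big]\le\mathbb E V(I_s)\le e^{-\gamma_0s}.
$$
So the spectral measure of $\chi_I-\pi(\chi_I)$ for $-\mathcal L_0$ is supported in $[\gamma_0,\infty)$. These functions span a dense subspace of the centred functions. ∎

The next lemma shows that slowly relaxing functions have little energy on edges with a neighbouring particle.

**Lemma 4.2.** *For every $f$ in the domain of $\mathcal L_0$,*
$$
\mathcal B(f)\le Cq\,\mathcal E_0(f)+Cq^{-1}\|\mathcal L_0f\|^2 .
$$

*Proof.* It suffices to treat local $f$. Let $e,e'$ be adjacent edges. The functions $\chi_I$, with $I$ a subset of their three sites, form a basis of the functions of these sites. By (2.1), $h_e+h_{e'}$ is block triangular in this basis when the sets are ordered by their number of walls among $e,e'$. The eigenvalues are $0$ for no wall, $1\pm\sqrt{r(1-r)}$ for one wall, and $2$ for two walls.

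All non-zero eigenvalues are at least $1/2$, so $(h_e+h_{e'})^2\ge\frac12(h_e+h_{e'})$. Since $h_e$ and $h_{e'}$ are orthogonal projections, this reads
$$
2\langle h_ef,h_{e'}f\rangle\ge-\tfrac12\big(\|h_ef\|^2+\|h_{e'}f\|^2\big).
$$
For disjoint edges the projections commute. Expanding $\|\sum_eh_ef\|^2$ therefore gives
$$
\sum_{e\cap e'=\emptyset}\|h_{e'}h_ef\|^2\le\|\mathcal L_0f\|^2. \tag{4.1}
$$

Now fix a function $\psi$ and a site $y$, and put $e_i=\{y+i,y+i+1\}$. Let $a_i$ be the norm of $\psi$ restricted to the event that the first particle in $[y,\infty)$ is at $y+i$. Then $\sum_ia_i^2\le\|\psi\|^2$. If $\psi$ is replaced by $E_{e_i}\psi$, then $a_i=p^{-1/2}a_{i+1}$ exactly. In general, the triangle inequality gives
$$
a_i\le p^{-1/2}a_{i+1}+C\|h_{e_i}\psi\|.
$$
For $0\le i\le1/q$ we deduce $a_0^2\le Ca_i^2+Cq^{-1}\sum_{l\ge0}\|h_{e_l}\psi\|^2$. Averaging over these $i$ yields
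$$
\|\eta_y\psi\|^2\le Cq\|\psi\|^2+Cq^{-1}\sum_{l\ge0}\|h_{e_l}\psi\|^2 .
$$
For $e=\{x,x+1\}$, apply this with $\psi=h_ef$ and $y=x+2$, and apply its mirror image at $x-1$. Sum over $e$ and use (4.1). ∎

*Proof of Theorem 1.5.* We begin with the lower bound. We have
$$
\mathcal E(f)=\sum_{\text{births}}\pi(\eta)\,q\,c_x(\eta)\big(f(\eta\cup\{x\})-f(\eta)\big)^2 .
$$
Given the configuration outside $e$, the contribution to $\|h_ef\|^2$ is at most
$$
qp\big[(f(10)-f(11))^2+(f(01)-f(11))^2\big],
$$
because a conditional mean minimizes the quadratic error.

Distribute each term of $\mathcal E$ equally among the edges joining $x$ to an occupied neighbour. An edge with $\beta_e=0$ receives the weight $1$ from each of its two births. Any other edge receives at least $\theta:=\min(1,\kappa/2)$. Hence
$$
q^{-1}\mathcal E(f)\ge\mathcal E_0(f)-(1-\theta)\mathcal B(f). \tag{4.2}
$$

Let $f$ be local and centred. Write $f=f_1+f_2$, where $f_1$ is its spectral projection onto $[0,q^2/\theta]$ for $-\mathcal L_0$. Lemma 4.2 gives $\mathcal B(f_1)\le Cq\,\mathcal E_0(f_1)$. Since $\mathcal B$ is a non-negative quadratic form,
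$$
(1-\theta)\mathcal B(f)\le C\mathcal B(f_1)+(1-\theta/2)\mathcal B(f_2).
$$
By (4.2) and Lemma 4.1,
$$
q^{-1}\mathcal E(f)\ge(1-Cq)\mathcal E_0(f_1)+\tfrac\theta2\mathcal E_0(f_2)\ge(1-Cq)\gamma_0\|f_1\|^2+\tfrac12q^2\|f_2\|^2 .
$$
As $\gamma_0=(1+O(q))q^2/4$, we obtain $\gamma(q)\ge(1-Cq)q^3/4$.

For the upper bound, start in $\pi$ and take the deterministic interval $J_0=(0,1)$. The covariance of the events $\{\Xi^q_0\cap J_0=\emptyset\}$ and $\{\Xi^q_t\cap J_0=\emptyset\}$ is at most $e^{-\gamma(q)Tt}$. By Theorem 1.3 and Lemma 2.1, it converges to
$$
\mathbb E\big[e^{-2|J_0\cup J_t|}-e^{-2|J_0|-2|J_t|}\big]\ge c\,\mathbb P\big(J_t\subset J_0,\ |J_t|\ge\tfrac12\big).
$$
Without the drifts, the last probability decays polynomially in $t$. Restoring the two drifts multiplies it by at least $ce^{-t}$, by Girsanov's formula, with $c$ independent of $t$. Letting first $q\to0$ and then $t\to\infty$ gives $\limsup_{q\to0}\gamma(q)T\le1$. ∎

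### 4.2 Convergence to equilibrium

We first show that the particles cannot escape from the origin. Put $R(\eta):=\frac q2\operatorname{dist}(0,\eta)$.

**Lemma 4.3.** *For all sufficiently small $q$ and every $\eta\ne\emptyset$, $\ \sup_{s\ge0}\mathbb E_\eta e^{R(\eta(s))}<\infty$.*

*Proof.* Let $B$ be a standard Brownian motion. By Theorem 1.3 and compactness of $\mathcal K$,
$$
\limsup_{q\to0}\ \sup_{\eta\ni0}\mathbb P_\eta\Big(\sup_{s\le\varepsilon T}R(\eta(s))\ge1\Big)\le\mathbb P\Big(\sup_{t\le\varepsilon}|B_t+t|\ge1\Big).
$$
Fix $\varepsilon>0$ such that the right-hand side is smaller than $e^{-6}$.

A dying particle has an occupied neighbour, so $R$ increases by at most $q/2$ at each flip. Let $\sigma_i$ be the first time at which $R\ge R(\eta)+2i$. Between $\sigma_i$ and $\sigma_{i+1}$, the macroscopic unit neighbourhood of a particle nearest to the origin at time $\sigma_i$ must become empty. By translation invariance and the strong Markov property, this passage takes time at most $\varepsilon T$ with conditional probability at most $e^{-6}$.

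At most $1/\varepsilon$ longer passages fit into $[0,T]$. Hence $\mathbb P_\eta(\sigma_i\le T)\le2^ie^{-6(i-1/\varepsilon)}$, and
$$
\mathbb E_\eta\exp\Big(2\sup_{s\le T}\big(R(\eta(s))-R(\eta)\big)\Big)\le C \tag{4.3}
$$
uniformly in $\eta\ne\emptyset$ and in small $q$.

Suppose now that $R(\eta)\ge2$. Translate and reflect so that a nearest particle sits at $0$ and the former origin sits at the macroscopic position $R(\eta)$. In these coordinates, the increment of $R$ over time $T$ is at most $\operatorname{dist}(2,\Xi_1^q)-2$. The exponential of this bound is uniformly integrable by (4.3). Every limit of $\Xi^q_1$ contains a point distributed as $B_1+1$. Consequently,
$$
\limsup_{q\to0}\ \sup_{\eta:\,R(\eta)\ge2}\mathbb E_\eta e^{R(\eta(T))-R(\eta)}\le\mathbb E e^{|1-B_1|-2}\le e^{-1/2}+e^{-5/2}<0.7 .
$$
Together with (4.3), this gives $\mathbb E_\eta e^{R(\eta(T))}\le0.7\,e^{R(\eta)}+C$ for all $\eta\neq\emptyset$ and small $q$. Iterate, and use (4.3) for the intermediate times. ∎

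*Proof of Theorem 1.6.* For a spin system on $\mathbb Z$ with translation-invariant rates of finite range, every weak limit point of the law at time $t\to\infty$ is invariant [Mo95, RV96]. Let $\mu$ be such a limit point. By Lemma 4.3, it does not charge the empty configuration.

Its finite marginals are therefore strictly positive, and (3.5) applies with $H_n'=0$. Taking $v=1$ and using $\delta_n\le2$ shows that the increasing sequence $D_n$ is bounded. Hence $\delta_n\le D_{n+1}-D_n\to0$. Letting $n\to\infty$ and then $v\to\infty$ in (3.5) gives $D_n=0$ for all $n$.

So $\mu$ satisfies detailed balance for every birth. Births and deaths inside $\Lambda_n$ connect all non-empty subsets of $\Lambda_n$. The marginals of $\mu$ and $\pi$ on $\Lambda_n$ therefore agree after conditioning on the presence of a particle. Under both measures the probability of this condition tends to one as $n\to\infty$. Thus $\mu=\pi$. ∎

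## References

[BBD90] D. ben-Avraham, M. A. Burschka, C. R. Doering. Statics and dynamics of a diffusion-limited reaction: anomalous kinetics, nonequilibrium self-ordering, and a dynamic transition. *J. Stat. Phys.* 60 (1990).

[BBGW19] J. Blath, E. Buzzoni, A. González Casanova, M. Wilke Berenguer. Separation of time-scales for the seed bank diffusion and its jump-diffusion limit. arXiv:1903.11795.

[BCMRT13] O. Blondel, N. Cancrini, F. Martinelli, C. Roberto, C. Toninelli. Fredrickson–Andersen one spin facilitated model out of equilibrium. *Markov Process. Related Fields* 19 (2013).

[BDT19] O. Blondel, A. Deshayes, C. Toninelli. Front evolution of the Fredrickson–Andersen one spin facilitated model. *Electron. J. Probab.* 24 (2019).

[CMRT08] N. Cancrini, F. Martinelli, C. Roberto, C. Toninelli. Kinetically constrained spin models. *Probab. Theory Related Fields* 140 (2008).

[EFS17] A. Etheridge, N. Freeman, D. Straulino. The Brownian net and selection in the spatial Λ-Fleming–Viot process. *Electron. J. Probab.* 22 (2017).

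[EK86] S. N. Ethier, T. G. Kurtz. *Markov Processes: Characterization and Convergence.* Wiley, 1986.

[FA84] G. H. Fredrickson, H. C. Andersen. Kinetic Ising model of the glass transition. *Phys. Rev. Lett.* 53 (1984).

[Fr90] J. Fritz. On the diffusive nature of entropy flow in infinite systems. *Comm. Math. Phys.* 133 (1990).

[GTZ20] B. Garrod, R. Tribe, O. Zaboronski. Examples of interacting particle systems on ℤ as Pfaffian point processes: coalescing-branching random walks and annihilating random walks with immigration. *Ann. Henri Poincaré* 21 (2020).

[HMT22] I. Hartarsky, F. Martinelli, C. Toninelli. Coalescing and branching simple symmetric exclusion process. *Ann. Appl. Probab.* 32 (2022).

[HS77] R. Holley, D. Stroock. In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state. *Comm. Math. Phys.* 55 (1977).

[Kn88] S. Knabe. Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. *J. Stat. Phys.* 52 (1988).

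[Mo95] T. S. Mountford. A coupling of infinite particle systems. *J. Math. Kyoto Univ.* 35 (1995).

[MST25] F. Martinelli, A. Shapira, C. Toninelli. Long time behaviour of one facilitated kinetically constrained models: results and open problems. Preprint, 2025.

[MV19] T. Mountford, G. Valle. Exponential convergence for the Fredrickson–Andersen one-spin facilitated model. *J. Theoret. Probab.* 32 (2019).

[NRS15] C. M. Newman, K. Ravishankar, E. Schertzer. Brownian net with killing. arXiv:1309.5651.

[NS93] C. Neuhauser, A. Sudbury. The biased annihilating branching process. *Adv. Appl. Probab.* 25 (1993).

[RS03] F. Ritort, P. Sollich. Glassy dynamics of kinetically constrained models. *Adv. Phys.* 52 (2003).

[RV96] A. F. Ramírez, S. R. S. Varadhan. Relative entropy and mixing properties of interacting particle systems. *J. Math. Kyoto Univ.* 36 (1996).

[SS08] R. Sun, J. M. Swart. The Brownian net. *Ann. Probab.* 36 (2008).

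[SSS17] E. Schertzer, R. Sun, J. M. Swart. The Brownian web, the Brownian net, and their universality. arXiv:1506.00724.

[SSY24] R. Sun, J. M. Swart, J. Yu. Universality of the Brownian net. arXiv:2401.09370.
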